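\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Steady bores with vorticity:\\ critical layers and returning particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steady bores are constructed for the exact Euler equations in a single layer of homogeneous fluid, with a flat bed, constant surface pressure and no dissipation. Any two depths whose ratio is less than two are joined by a smooth monotone bore on a suitable current with a critical layer, and there are undular bores as well. Near a linear current with a critical layer, bores appear under perturbations of the vorticity function which are small in $C^\alpha$ for $\alpha<1/2$, but not for $\alpha>1/2$.
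\end{abstract}

\section{Introduction}
A bore is a change in the level of the water which travels along a channel. Bores are seen in many tidal rivers, and over moderate distances they appear to keep both their shape and their speed. One may therefore ask whether the equations of an ideal fluid, which have periodic and solitary travelling waves, also have travelling bores. For a single homogeneous layer the accepted answer has long been that they do not. We show that they do, provided that the current is rotational and overtakes the bore in part of the fluid.

The classical argument is due to Rayleigh \cite{Ra}. Two uniform streams of different depths cannot carry the same fluxes of mass, momentum and energy, so an irrotational bore must lose energy. Benjamin and Lighthill \cite{BL} found that some loss is needed even if a train of waves is allowed behind the front. Wheeler \cite{Wh} extended the non-existence of bores to arbitrary vorticity, assuming that no particle moves as fast as the wave. There are results of the same kind for stratified water \cite{CWW18} and for constant vorticity \cite{HW}, and they supply the compactness in the global theory of solitary waves (see also \cite{CWZ1}).

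Bores have accordingly been sought in other settings. They exist on the interface between two fluids \cite{AT,CWW20}. Stevenson and Tice \cite{ST} constructed them for a viscous layer on an inclined plane, and Chu, Wang and Zhang \cite{CWZ2} for an inviscid layer driven by a surface pressure with different limits at the two ends. Between rigid walls there are also steady Euler flows joining different shear flows \cite{DR}. As far as we know, no bore has been found in one homogeneous inviscid layer at constant surface pressure, and the question has remained open for general vorticity when critical layers are allowed.

Our starting point is an idea of Ehrnstr\"om and Villari \cite{EV}. They linearized around a current of negative vorticity which is slower than the wave at the bed and faster at the surface, and read the flow from the phase portrait of the stream function. A small disturbance then makes the streamlines near the critical layer turn around. In their periodic setting the result is a cat's-eye vortex, and exact waves of that type were later found in \cite{Wa,EEW,KK,CSV}. We apply the same mechanism to a disturbance which is monotone. The streamlines still turn, but they do not close. \emph{Part of the fluid then returns to the end from which it came, and the momentum that it gives up in turning supports the difference in level.}

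It is found that any two depths $d_-<d_+<2d_-$ are joined by an exact, smooth and strictly monotone bore (Theorem~\ref{thm:main}). Its vorticity is a smooth negative function of the stream function, which is determined as part of the construction. The flow has one critical layer but no stagnation points. There are also undular bores, which are flat at one end and periodic at the other (Theorem~\ref{thm:undular}). Bores exist arbitrarily close to every current with a critical layer considered in \cite{EV}, if the vorticity function is measured in $C^\alpha$ with $\alpha<1/2$, and this fails for $\alpha>1/2$ (Theorem~\ref{thm:threshold}). Some restriction on the depths is needed, since for flows of our type their ratio is always less than three (Theorem~\ref{thm:three}).

Two further ideas are borrowed. That the distribution on turning orbits can be found from an Abel equation goes back to Bernstein, Greene and Kruskal \cite{BGK}, and recirculating flows have been treated in this spirit within the long-wave approximation \cite{VB,TB}. That a vorticity perturbation concentrated at the critical layer leads to a threshold of regularity was shown for Couette flow by Lin and Zeng \cite{LZ}. The main difficulty here lies in passing to the exact equations. A current with a critical layer carries a steady linear wave, so an approximate bore will in general radiate. We cancel the radiation by a small, rapidly oscillating relabelling of the returning streamlines.

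Section~\ref{sec:prel} contains the equations and their laminar solutions. The approximate bores and the linear theory are developed in Section~\ref{sec:lin}, and the exact bores are obtained in Section~\ref{sec:bores}. Section~\ref{sec:paths} describes the motion of the particles, and Section~\ref{sec:summary} discusses what remains open.

\section{Preliminaries}\label{sec:prel}
Consider a two-dimensional flow of unit density, viewed in a frame which moves with the wave speed $c$. The bed is $y=0$, the free surface is $y=\eta(x)$, and $g>0$ is the acceleration of gravity. The velocity $(u,v)$ and the pressure $P$ satisfy
\[
u_x+v_y=0,\qquad (u-c)u_x+vu_y=-P_x,\qquad (u-c)v_x+vv_y=-P_y-g,
\]
with $v=0$ on the bed, and with $v=(u-c)\eta'$ and $P=P_0$ on the surface. Introduce the stream function by $\psi_y=u-c$, $\psi_x=-v$, and let the vorticity be $v_x-u_y=\gamma(\psi)$ for a smooth function $\gamma$. This leads to
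\begin{equation}\label{eq:problem}
\begin{aligned}
\Delta\psi+\gamma(\psi)&=0 &&\text{in } 0<y<\eta(x),\\
\psi&=m &&\text{on } y=0,\\
\psi=0,\quad |\nabla\psi|^2+2g\eta&=Q &&\text{on } y=\eta(x),
\end{aligned}
\end{equation}
where $m$ and $Q$ are constants. Every solution of \eqref{eq:problem} solves the Euler problem, with
\[
P=P_0+\tfrac12Q-\tfrac12|\nabla\psi|^2-W(\psi)-gy,\qquad W(s)\equiv\int_0^s\gamma .
\]

A \emph{stream} is a solution $\psi=U(y)$, $\eta=d$. A \emph{bore} is a smooth solution which tends to streams $U_\pm$ of different depths $d_\pm$ as $x\to\pm\infty$. By this we mean that $\eta(x)-d_\pm$ and $\psi(x,z\eta(x))-U_\pm(zd_\pm)$ tend to zero together with their first derivatives, uniformly for $0\le z\le1$. Since \eqref{eq:problem} is invariant under $x\mapsto-x$, we take $d_-<d_+$.

We call $\gamma$ \emph{admissible} if it is smooth, negative, and constant near each of $\pm\infty$. Then $W$ is a decreasing diffeomorphism of $\R$, and we put
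\[
\sigma(w)\equiv-1/\gamma(W^{-1}(w))>0 .
\]
Conversely, a smooth positive $\sigma$ which is constant near $\pm\infty$ determines an admissible $\gamma$ through $W^{-1}(w)=-\int_0^w\sigma$.

For negative $\gamma$ every stream is convex, and its \emph{energy} $E=\frac12U'^2+W(U)$ is independent of $y$. The stream has a \emph{critical layer} if $U'(0)<0<U'(d)$. It then decreases from $m$ to $W^{-1}(E)$ and increases from there to $0$. There is exactly one such profile for each $E>E_0\equiv\max(0,W(m))$, and its depth is
\begin{equation}\label{eq:D}
D(E)=\int_0^E\frac{\sigma(w)\,dw}{\sqrt{2(E-w)}}+\int_{W(m)}^E\frac{\sigma(w)\,dw}{\sqrt{2(E-w)}} .
\end{equation}
The Bernoulli condition in \eqref{eq:problem} becomes
\begin{equation}\label{eq:bern}
E+gD(E)=Q/2 .
\end{equation}

We shall use Abel's transform and its classical inverse,
\begin{equation}\label{eq:abel}
\A f(E)=\sqrt2\int_{-\infty}^E\frac{f(w)\,dw}{\sqrt{E-w}},\qquad
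\A^{-1}\delta(w)=\frac1{\pi\sqrt2}\int_{-\infty}^w\frac{\delta'(E)\,dE}{\sqrt{w-E}} .
\end{equation}
The identity $\A\A^{-1}\delta=\delta$ holds whenever $\delta$ is locally absolutely continuous and vanishes on a half-line $(-\infty,e]$. The function $\A^{-1}\delta$ vanishes on the same half-line, and it is smooth if $\delta$ is.

\section{The linearization}\label{sec:lin}
We shall linearize around a stream whose depth changes slowly. This requires a whole interval of streams with the same constants. Say that an admissible $\gamma$ and numbers $m$, $Q$, $0<d_-<d_+$ define a \emph{conjugate family} if
\[
E(h)\equiv Q/2-gh>E_0\quad\text{and}\quad D(E(h))=h\qquad\text{for } d_-\le h\le d_+ .
\]

\begin{lem}\label{lem:family}
Whenever $0<d_-<d_+<2d_-$ there is a conjugate family with these depths.
\end{lem}
\begin{proof}
Take $m=0$, $0<e<g(d_--d_+/2)$ and $Q=2(gd_++e)$. Then $e\le E(h)<gd_+/2$. Let $\vartheta$ be non-decreasing and smooth on $(0,\infty)$, zero for $E\le0$, a positive multiple of $\sqrt E$ for small $E>0$, and equal to $1$ for $E\ge e$. Put
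\[
\delta(E)=\vartheta(E)(Q/2-E)/g,\qquad \sigma=\A^{-1}\delta\quad\text{on }(0,\infty).
\]
The function $\sigma$ is smooth. It is affine near $0$, where $\delta$ is a combination of $E^{1/2}$ and $E^{3/2}$. Since $\delta'\ge d_+\vartheta'-\vartheta/g$ and $\vartheta$ is non-decreasing,
\[
\pi\sqrt2\,\sigma(w)\ge\frac{\vartheta(w)}{\sqrt w}\Big(d_+-\frac{2w}g\Big).
\]
Hence $\sigma$ has a positive lower bound on $(0,E(d_-)]$. Extend it from this interval to a smooth positive function on $\R$, constant near $\pm\infty$. By \eqref{eq:D} we get $D(E(h))=\delta(E(h))=h$.
\end{proof}

For the rest of this section we fix an arbitrary conjugate family. Its stream of depth $h$ is written $U(h,y)$. This is a smooth function on the compact set
\[
K=\{(h,y): d_-\le h\le d_+,\ 0\le y\le h\}.
\]
Let $y_c(h)$ be the zero of $U_y$, let $s(h)=U(h,y_c)=W^{-1}(E(h))$ be the least value of $U$, and put $V=\partial_hU$. Then $s'>0$ and $s(d_+)<\min(0,m)$. We write $\ip\cdot\cdot$ for the inner product of $L^2(0,h)$.

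\subsection{The dispersion relation}
A steady linear wave $e(y)\cos kx$ on the stream $U(h,\cdot)$ corresponds to an eigenvalue $\nu=-k^2$ of
\begin{equation}\label{eq:SL}
-e_{yy}-\gamma'(U)e=\nu e,\qquad e(0)=0,\qquad e_y(h)=\kappa e(h),\qquad
\kappa\equiv\frac{U_yU_{yy}+g}{U_y^2}\Big|_{y=h}.
\end{equation}
For constant vorticity this is the dispersion relation $k\coth kh=\kappa$ of \cite{EV}.

\begin{lem}\label{lem:disp}
Problem \eqref{eq:SL} has exactly one negative eigenvalue, $-k(h)^2$. The next eigenvalue is zero, with eigenfunction $V$. Moreover $V_y(h,0)>0$ and $V(h,y_c)>0>V(h,h)$.
\end{lem}
\begin{proof}
Differentiating the equations of the stream with respect to $h$ shows that $V$ solves \eqref{eq:SL} with $\nu=0$, and that $V=-U_y$ at $y=h$. Differentiating the energy gives
\[
U_yV_y-U_{yy}V=-g .
\]
The stated signs follow, and so does $(V/U_y)_y<0$ for $y\ne y_c$. On $[0,y_c)$ the quotient $V/U_y$ decreases from $0$, and on $(y_c,h]$ it decreases from $+\infty$ to $-1$. Thus $V$ has exactly one zero in $(0,h)$. By Sturm's oscillation theorem it is the second eigenfunction.
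\end{proof}

Let $e_1$ and $e_2=V/\ip VV^{1/2}$ be the first two normalized eigenfunctions, with $e_1>0$ for $y>0$, and take $k>0$. The eigenvalues are simple, so these are all smooth functions on $K$. By compactness, the quadratic form of \eqref{eq:SL} is coercive in $H^1(0,h)$ on the orthogonal complement of $e_1$ and $e_2$, uniformly in $h$.

The zero eigenvalue gives rise to solvability conditions. The next lemma shows that they can be met by changing the vorticity function.

\begin{lem}\label{lem:onto}
For every $r\in C^\infty[d_-,d_+]$ there is $G\in C_c^\infty(\R)$ with $\ip{G(U)}V=r(h)$. If $r$ vanishes near $d_+$, then $G$ can be taken with support in $(-\infty,s(d_+))$.
\end{lem}
\begin{proof}
Choose a smooth $\delta$ with $\delta(E(h))=\int_{d_+}^hr$ which vanishes on $(-\infty,e]$ for some $e>E_0$. In the second case we can take $e>E(d_+)$. Put $\Gamma=-\gamma\cdot(\A^{-1}\delta)\circ W$. The substitution $w=W(U)$ on both sides of $y_c$ gives
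\[
\int_0^h\Gamma(U)\,dy=\A\A^{-1}\delta\,(E(h))=\int_{d_+}^hr .
\]
Since $\Gamma(0)=0$, differentiation yields $\ip{\Gamma'(U)}V=r$. Let $G$ be $\Gamma'$, cut off below $s(d_-)-1$.
\end{proof}

\subsection{The long-wave approximation}
Let $\mu>0$ be small, and from now on let
\[
X=\mu x,\qquad h=\frac{d_-+d_+e^X}{1+e^X},\qquad p=\frac{dh}{dX}=\frac{(h-d_-)(d_+-h)}{d_+-d_-}.
\]
Note that $p$ is comparable to $e^{-|X|}$. A function on $K$ is regarded as a function on $\Omega=\{0<y<h(\mu x)\}$. A dot denotes $\partial_X$, which acts on such functions as $p\,\partial_h$. For functions of $x$ a prime denotes $d/dx$. Constants never depend on $\mu$.

\begin{lem}\label{lem:approx}
For small $\mu$ there are $\psi^\mu\in C^\infty(K)$, an admissible $\gamma_\mu$, and numbers $g_\mu$, $Q_\mu$, with $\psi^\mu(h,0)=m$, $\psi^\mu(h,h)=0$ and
\[
\psi^\mu=U+\mu^2\psi_1+O(\mu^4),\quad \gamma_\mu=\gamma+\mu^2\gamma_1+O(\mu^4),\quad (g_\mu,Q_\mu)=(g,Q)+O(\mu^{30}),
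\]
such that the errors
\[
R_1=\Delta\psi^\mu+\gamma_\mu(\psi^\mu),\qquad R_2=|\nabla\psi^\mu|^2\big|_{y=h}+2g_\mu h-Q_\mu
\]
are $O(\mu^{30})$ and vanish for $h=d_\pm$. The estimates hold in every $C^j$-norm on $K$, $\R$ and $[d_-,d_+]$, as appropriate.
\end{lem}
\begin{proof}
We have $\Delta=\partial_y^2+\mu^2(p\,\partial_h)^2$, and $|\nabla\psi|^2=(1+\mu^2p^2)\psi_y^2$ on $y=h$ if $\psi$ vanishes there. Insert $\bar\psi=U+\sum_{j=1}^{14}\mu^{2j}\psi_j$ and $\gamma_\mu=\gamma+\sum_{j=1}^{14}\mu^{2j}\gamma_j$ into \eqref{eq:problem}, with $\eta=h$. The terms of order $\mu^{2j}$ give
\[
\partial_y^2\psi_j+\gamma'(U)\psi_j=f_j-\gamma_j(U),\qquad \psi_j(h,h)=0,\quad \partial_y\psi_j(h,h)=b_j(h),\quad \psi_j(h,0)=0,
\]
where $f_j$ and $b_j$ are smooth and determined by the earlier terms. Solve this as an initial value problem from $y=h$. By Green's identity,
\[
\psi_j(h,0)V_y(h,0)=\ip{f_j-\gamma_j(U)}V-b_jV(h,h).
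\]
Lemma~\ref{lem:onto} provides $\gamma_j\in C_c^\infty(\R)$ for which the right-hand side vanishes. Hence $\psi_j(h,0)=0$, and $\bar\psi$ has errors $O(\mu^{30})$.

It remains to correct the ends. Since $V(h,h)\neq0$, the operator $\partial_y^2+\gamma'(U)$ is invertible under Dirichlet conditions. By the inverse function theorem there are solutions $U^\mu_\pm=\bar\psi(d_\pm,\cdot)+O(\mu^{30})$ of $U''+\gamma_\mu(U)=0$, $U(0)=m$, $U(d_\pm)=0$. Evaluate the two corrections at $yd_\pm/h$, interpolate linearly in $h$, and add the result to $\bar\psi$. This defines $\psi^\mu$. Finally determine $g_\mu$ and $Q_\mu$ from the two linear equations $(U^\mu_\pm)'(d_\pm)^2+2g_\mu d_\pm=Q_\mu$.
\end{proof}

To remove the remaining error we change the vorticity once more, now only on streamlines which do not reach the deep end. Let $W_\mu(s)=\int_0^s\gamma_\mu$, let $E_\mu$ be the energy of $U^\mu_-$, and put
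\[
\Pi[\psi]=|\nabla\psi|^2+2W_\mu(\psi)-2E_\mu .
\]

\begin{lem}\label{lem:relabel}
Let $q\in C_c^\infty(-\infty,s(d_+))$, and define $\Phi$ by $\Phi(0)=0$, $\Phi'(s)=\exp\int_0^sq$. If
\begin{equation}\label{eq:modified}
\Delta\psi+\gamma_\mu(\psi)+q(\psi)\Pi[\psi]=0,
\end{equation}
then $\hat\psi=\Phi(\psi)$ satisfies $\Delta\hat\psi+\hat\gamma(\hat\psi)=0$, where
\[
\hat\gamma\circ\Phi=\Phi'\cdot\big(\gamma_\mu+2q\,(W_\mu-E_\mu)\big).
\]
The map $\Phi$ is the identity on a neighbourhood of $[s(d_+),\infty)$, so the boundary conditions are unaffected.
\end{lem}
\begin{proof}
Insert \eqref{eq:modified} into $\Delta\hat\psi=\Phi'(\psi)\big(\Delta\psi+q(\psi)|\nabla\psi|^2\big)$.
\end{proof}

The advantage of \eqref{eq:modified} is that the new term decays at both ends. Indeed $\Pi_\mu\equiv\Pi[\psi^\mu]$ vanishes for $h=d_-$, whence
\begin{equation}\label{eq:Pi}
\Pi_\mu=\Pi_0+(h-d_-)\,O(\mu^2),\qquad \Pi_0\equiv-2g(h-d_-).
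\end{equation}
On the other hand, if the support of $q$ is kept in a fixed compact subset of $(-\infty,s(d_+))$ and $\mu$ is small, then $q(\psi^\mu)=0$ for $h$ in a fixed neighbourhood of $d_+$.

\subsection{The linear problem}
Let $\varrho(X)=\cosh^\beta X$. For functions on $\Omega$, on a strip, or on $\R$, let $\CC^j$ be the space with norm
\[
|f|_j^2=\sum_{l\in\mathbb Z}\varrho(\mu l)^2\,\|f\|^2_{C^{j,1/2}(\{|x-l|\le1\})}.
\]
The linearization of \eqref{eq:modified} and of the boundary conditions will turn out to be
\begin{equation}\label{eq:linear}
\begin{aligned}
\Delta\varphi+\gamma_\mu'(\psi^\mu)\varphi+q(\psi^\mu)\Pi_\mu&=f&&\text{in }\Omega,\\
\varphi_y-\mu p\,\varphi_x-\kappa_\mu\varphi&=f_s&&\text{on }y=h,\\
\varphi&=0&&\text{on }y=0,
\end{aligned}
\end{equation}
where
\[
\kappa_\mu=\frac{\frac12\partial_y|\nabla\psi^\mu|^2+g_\mu}{(\psi^\mu_y)^2}\Big|_{y=h}=\kappa+\mu^2\kappa_1(h)+O(\mu^4).
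\]

\begin{thm}\label{thm:linear}
There are $\beta\in(3/4,1)$, an integer $n$ and, for small $\mu$, a real-linear map $(t,\tau)\mapsto q$ on $\mathbb C\times\R^n$ with the following properties. The functions $q$ are supported in a fixed compact subset of $(-\infty,s(d_+))$, and $\|q\|_{C^j}\le C_j\mu^{-j}(|t|+|\tau|)$. For $f\in\CC^0$ and $f_s\in\CC^1$, problem \eqref{eq:linear} has a solution $(\varphi,t,\tau)$, depending linearly on the data, with
\[
|\varphi|_2+|t|+|\tau|\le C\mu^{-3}\big(|f|_0+|f_s|_1\big).
\]
\end{thm}

\begin{rem}
The parameter $\tau$ takes care of the zero eigenvalue in Lemma~\ref{lem:disp}. The complex number $t$ cancels the amplitude and phase of the radiated wave, which belongs to the negative eigenvalue.
\end{rem}

\begin{proof}
\emph{The splitting.} Put $\|a\|_\pm^2=\int\varrho^{\pm2}|a|^2\,dX$, where for a function on $\Omega$ we read $|a|^2$ as $\ip aa$. We first look for a weak solution with $\varrho\varphi\in H^1(\Omega)$, using test functions with $\varrho^{-1}\tilde\varphi\in H^1(\Omega)$, both vanishing on the bed. The equation is
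\begin{equation}\label{eq:weak}
B(\varphi,\tilde\varphi)-\int\ip{q(\psi^\mu)\Pi_\mu}{\tilde\varphi}\,dX=\ell(\tilde\varphi),
\end{equation}
where $\ell(\tilde\varphi)=\int(f_s\tilde\varphi|_{y=h}-\ip f{\tilde\varphi})\,dX$ and
\[
B(\varphi,\tilde\varphi)=\int\Big(\ip{\nabla\varphi}{\nabla\tilde\varphi}-\ip{\gamma_\mu'(\psi^\mu)\varphi}{\tilde\varphi}-\kappa_\mu\varphi\tilde\varphi|_{y=h}\Big)\,dX .
\]
Write
\[
\varphi=a_1(x)e_1+a_2(x)e_2+\varphi_3,\qquad \tilde\varphi=b_1(x)e_1+b_2(x)e_2+\tilde\varphi_3,
\]
with $\varphi_3$ and $\tilde\varphi_3$ orthogonal to $e_1$ and $e_2$ for each $x$. The three components of $\varphi$ are given the norms
\[
\|a_1\|_++\|a_1'\|_+,\qquad \|a_2\|_++\|\dot a_2\|_+,\qquad \|\varphi_3\|_++\|\nabla\varphi_3\|_+,
\]
and those of $\tilde\varphi$ the same norms with $\|\cdot\|_-$. Observe that the second norm contains the slow derivative, so that $a_2'=\mu\dot a_2$ gains a factor $\mu$. Define
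\begin{gather*}
B_1=\int(a_1'b_1'-k^2a_1b_1)\,dX,\qquad B_2=\int(\dot a_2\dot b_2+J(h)a_2b_2)\,dX,\\
B_3=\int\Big(\ip{\nabla\varphi_3}{\nabla\tilde\varphi_3}-\ip{\gamma'(U)\varphi_3}{\tilde\varphi_3}-\kappa\varphi_3\tilde\varphi_3|_{y=h}\Big)\,dX .
\end{gather*}
We claim that, for a suitable smooth $J$ independent of $\mu$, the remainder $B-B_1-\mu^2B_2-B_3$ has norm $O(\mu)$ between the first and third components, $O(\mu^4)$ between the two second components, and $O(\mu^2)$ otherwise.

To see this, note first that the terms of $B$ without $x$-derivatives are diagonal up to $O(\mu^2)$, by \eqref{eq:SL}. The $x$-derivatives of $a_ie_i$ and $b_je_j$ contribute
\[
\delta_{ij}a_i'b_j'+\mu\big(a_i'b_j\ip{e_i}{\dot e_j}+a_ib_j'\ip{\dot e_i}{e_j}\big)+\mu^2a_ib_j\ip{\dot e_i}{\dot e_j}.
\]
For $i=j$ the middle term is $\mu(a_ib_i)'\ip{e_i}{\dot e_i}$, and an integration by parts turns it into $\mu^2a_ib_i$ times a smooth function of $h$. For $i\ne j$ we integrate by parts so that no derivative falls on the first component, and obtain $O(\mu^2)$. Next, for any smooth $F$ on $K$, the trace inequality gives
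\[
\ip{\partial_x\varphi_3}F=\ip{\varphi_3}F'+O(\mu)\|\varphi_3\|_{H^1(0,h)} .
\]
With $F=e_j$ this shows that $\ip{\partial_x\varphi_3}{b_j'e_j+\mu b_j\dot e_j}$ contributes $O(\mu)$. For $j=2$ its first part gains a factor $\mu$ from $b_2'$. So does its second part, after taking $F=\dot e_2$ and integrating by parts. The terms with $\tilde\varphi_3$ are symmetric to these. Collecting the coefficients of $\mu^2a_2b_2$ into $J$ proves the claim.

\emph{The third component.} The form $B_3$ is coercive on the unweighted space. Multiplication by $\varrho^{\pm1}$ preserves the orthogonality conditions, and conjugation with $\varrho$ changes the form by $O(\mu)$. By the Lax--Milgram lemma $B_3$ has an inverse of norm $O(1)$.

\emph{The second component.} Fix $\beta\in(3/4,1)$ with $\beta^2\ne J(d_\pm)$. After conjugation with $\varrho$, the limits of $-\partial_X^2+J$ at $\pm\infty$ have the symbols $(\xi\pm i\beta)^2+J(d_\pm)$, which have no real zeros. Hence $B_2$ defines a Fredholm operator, and this operator is independent of $\mu$. By density its range has a complement spanned by functions $r_1,\dots,r_n\in C_c^\infty(\R)$. Lemma~\ref{lem:onto} gives $G_j\in C_c^\infty(-\infty,s(d_+))$ with $\Pi_0\ip{G_j(U)}{e_2}=r_j(X)$. Put
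\[
q_2=\mu^2\sum_j\tau_jG_j .
\]
By \eqref{eq:Pi} we have $q_2(\psi^\mu)\Pi_\mu=O(\mu^2|\tau|p)$ and
\[
\ip{q_2(\psi^\mu)\Pi_\mu}{e_2}=\mu^2\sum_j\tau_jr_j+O(\mu^4|\tau|p).
\]
Here $\|p\|_+<\infty$, since $\beta<1$. The map which takes $(a_2,\tau)$ to the functional $\mu^2\big(B_2-\sum_j\tau_j\int r_jb_2\,dX\big)$ has a right inverse of norm $O(\mu^{-2})$.

\emph{The first component.} Let $\Theta(X)=\int_0^Xk\,dX$. Since $s(h(X))$ has a positive derivative, there is a smooth $\theta$ on $\R$ with $\theta'>0$ and $\theta(s(h(X)))=\Theta(X)$ for $|X|\le1$. Let $\chi\ge0$ be smooth, not identically zero, and supported in $\{s(h(X)):|X|<1\}$. Put
\[
q_1=\mu^{1/2}\chi\operatorname{Re}\big(te^{i\theta/\mu}\big),\qquad q=q_1+q_2 .
\]
The stated bounds on $q$ hold, and $q_1(\psi^\mu)\Pi_\mu=O(\mu^{1/2}|t|p)$. For $j=1,2$ we have
\[
\chi(\psi^\mu)\Pi_\mu e^{i\theta(\psi^\mu)/\mu}e_j=\big(\chi(U)\Pi_0e_j+O(\mu p)\big)e^{i\theta(U)/\mu}.
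\]
The amplitude vanishes near $y=0$ and $y=h$, and the error estimate holds for all its $y$-derivatives. The phase $\theta(U)$ has one critical point, $y_c$, which is a non-degenerate minimum. The stationary phase formula \cite[Theorem 7.7.5]{Ho} therefore gives, uniformly in $X$,
\begin{equation}\label{eq:phase}
\ip{q_1(\psi^\mu)\Pi_\mu}{e_j}=\mu\operatorname{Re}\big(tA_je^{i\Theta/\mu}\big)+O(\mu^2|t|p),
\end{equation}
where
\[
A_j(X)=e^{i\pi/4}\Big(\frac{2\pi}{\theta'(U)U_{yy}}\Big)^{1/2}\chi(U)\,\Pi_0\,e_j\Big|_{y=y_c}
\]
is supported in $|X|\le1$. For $j=2$ an integration by parts in $X$ shows that \eqref{eq:phase}, as a functional of $b_2$, has norm $O(\mu^2|t|)$. For $j=1$ we keep the leading part,
\[
\Lambda_t(b_1)=\mu\int\operatorname{Re}\big(tA_1e^{i\Theta/\mu}\big)b_1\,dX .
\]

The derivatives of $k$ decay exponentially in $X$. By the Liouville--Green approximation \cite[Chapter 6]{Ol}, the equation $Y''+k^2Y=0$ thus has a solution with
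\[
Y=k^{-1/2}e^{-i\Theta/\mu}+O(\mu),\qquad Y'=-ik^{1/2}e^{-i\Theta/\mu}+O(\mu)
\]
uniformly on $\R$. In particular its fundamental matrix and the inverse of that matrix are uniformly bounded. A bounded functional of $b_1$ can be written $L(b_1)=\int(F_0b_1+F_1b_1')\,dX$ with $\|F_i\|_+\le C\|L\|$, and $B_1=L$ means that $(a_1'-F_1)'+k^2a_1=-F_0$. Solve this by variation of constants, once from $+\infty$ and once from $-\infty$. The two solutions agree if $L(Y)=0$. In that case
\[
|a_1|+|a_1'-F_1|\le C\mu^{-1}\int_{|\xi|\ge|X|}\big(|F_0|+|F_1|\big)\,d\xi,
\]
and Young's inequality bounds the norm of $a_1$ by $C\mu^{-1}\|L\|$. Furthermore
\[
\Lambda_t(Y)=\frac{\mu t}2\int A_1k^{-1/2}\,dX+O(\mu^2|t|).
\]
The integral is not zero, because $e_1(h,y_c)>0$ and $\Pi_0<0$ give $A_1$ a constant argument. For any $L$ we can therefore choose $t=O(\mu^{-1}\|L\|)$ with $(L+\Lambda_t)(Y)=0$. Consequently $(a_1,t)\mapsto B_1-\Lambda_t$ has a right inverse of norm $O(\mu^{-1})$.

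\emph{The coupling.} Group the unknowns as $Z_1=(a_1,t)$, $Z_2=(a_2,\tau)$ and $Z_3=\varphi_3$. The terms of \eqref{eq:weak} not included in the three model operators are bounded by a constant times the first matrix below, whose rows belong to the test functions and whose columns belong to the unknowns. Applying the three right inverses gives the second matrix:
\[
\begin{pmatrix}\mu^2&\mu^2&\mu\\ \mu^2&\mu^4&\mu^2\\ \mu^{1/2}&\mu^2&\mu^2\end{pmatrix},
\qquad
\begin{pmatrix}\mu&\mu&1\\ 1&\mu^2&1\\ \mu^{1/2}&\mu^2&\mu^2\end{pmatrix}.
\]
In the norm $\|Z_1\|+\mu^{1/2}\|Z_2\|+\mu^{-1/4}\|Z_3\|$ the second matrix is $O(\mu^{1/4})$. A Neumann series thus solves \eqref{eq:weak}, with
\[
\|\varphi\|_++|t|+|\tau|\le C\mu^{-2}\big(\|f\|_++\|f_s\|_+\big)\le C\mu^{-3/2}\big(|f|_0+|f_s|_1\big).
\]
The coefficients and the boundary in \eqref{eq:linear} are uniformly smooth. Summing the local Schauder estimates we get
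\[
|\varphi|_2\le C\big(\mu^{-1/2}\|\varphi\|_++|q(\psi^\mu)\Pi_\mu|_0+|f|_0+|f_s|_1\big).
\]
Since $|q(\psi^\mu)\Pi_\mu|_0\le C\mu^{-3/2}(|t|+|\tau|)$, the theorem follows.
\end{proof}

\section{The exact bores}\label{sec:bores}
We now return to the nonlinear problem \eqref{eq:problem}.

\subsection{The case of a monotone surface}

\begin{thm}\label{thm:main}
Let $g>0$ and $0<d_-<d_+<2d_-$. Then there are an admissible vorticity function and constants $m$, $Q$ for which \eqref{eq:problem} has a bore with the depths $d_\pm$. It tends to its limits exponentially fast, both limiting streams have a critical layer, and
\[
\eta'>0,\qquad \psi_{yy}>0,\qquad \nabla\psi\ne0\qquad\text{everywhere.}
\]
More precisely, every conjugate family gives such a bore for all small $\mu$. Its vorticity function is $\gamma+O(\mu^2)$ in $C^1(\R)$, while $\eta-h$ and $\psi(x,z\eta)-U(h,zh)$ are $O(\mu^2)$ in $C^2$.
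\end{thm}

The proof rests on two lemmas. The first gives the solution, and the second controls it far from the front.

\begin{lem}\label{lem:exist}
For a conjugate family and small $\mu$ there is a bore with the depths $d_\pm$, the constants $m$, $Q_\mu$, $g_\mu$, and an admissible vorticity function $\hat\gamma=\gamma_\mu+O(\mu^{20})$ in $C^4(\R)$. The functions $\eta-h$ and $\psi(x,z\eta)-\psi^\mu(h,zh)$ are $O(\mu^{20})$ in $C^{2,1/2}$. Locally in the same norm, the bore differs from its limits by $O(e^{-\beta|X|})$. Moreover
\begin{equation}\label{eq:inner}
\psi_x(x,z\eta)=\mu p\,\big(V(h,zh)+O(\mu^2)\big)+O(\mu^{20}e^{-\beta|X|}).
\end{equation}
\end{lem}
\begin{proof}
We solve \eqref{eq:modified} with
\[
\eta=h+\zeta,\qquad \psi(x,z\eta)=\psi^\mu(h,zh)+\Psi(x,z),
\]
where $\zeta,\Psi\in\CC^2$, $\Psi=0$ for $z=0,1$, and $q$ is as in Theorem~\ref{thm:linear}. For $Z=(\Psi,\zeta,t,\tau)$ let $\F(Z)$ consist of the left-hand side of \eqref{eq:modified}, as a function of $(x,z)$, and of $|\nabla\psi|^2+2g_\mu\eta-Q_\mu$ on the surface.

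On a ball of small fixed radius, $q(\psi)$ vanishes for $X$ larger than a fixed number. By \eqref{eq:Pi} and Lemma~\ref{lem:approx}, $\F$ maps this ball smoothly into $\CC^0\times\CC^1$. Since $|p|_j=O(\mu^{-1/2})$, and since $D^2\F$ involves only the $C^3$-norm of $q$,
\[
\|\F(0)\|\le C\mu^{29},\qquad \|D^2\F\|\le C\mu^{-4}.
\]
As in \cite{EEW}, we use the unknown $\varphi(x,zh)=\Psi-z\zeta\psi^\mu_y$. This is an isomorphism with uniform bounds, since $\zeta=-\varphi/\psi^\mu_y$ on $y=h$. The first component of $D\F(0)Z$ is then the first left-hand side of \eqref{eq:linear} plus $z\zeta\,\partial_yR_1$. The second component is
\[
2\nabla\psi^\mu\cdot\nabla\varphi+\zeta\big(\partial_y|\nabla\psi^\mu|^2+2g_\mu\big)=2\psi_y^\mu\big(\varphi_y-\mu p\,\varphi_x-\kappa_\mu\varphi\big).
\]
As $R_1=O(\mu^{30})$, Theorem~\ref{thm:linear} gives a right inverse $M$ of $D\F(0)$ of norm $O(\mu^{-3})$. On a ball of radius $C'\mu^{29}$ the map $F\mapsto F-\F(MF)$ has Lipschitz constant $O(\mu^{19})$, and for large $C'$ it maps the ball into itself. Its fixed point yields a zero $Z=O(\mu^{26})$ of $\F$.

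Now apply Lemma~\ref{lem:relabel}, and call the new stream function $\psi$. Its limits are the streams $\Phi(U^\mu_-)$ and $U^\mu_+$. The estimates follow from those for $Z$, from $\|q\|_{C^j}=O(\mu^{26-j})$, and from $\psi^\mu_x=\mu p\,\partial_h\psi^\mu$. Finally, a $C^2$ solution of \eqref{eq:problem} with smooth $\gamma$ and with $\nabla\psi\ne0$ on the surface is smooth up to the boundary, and the surface is smooth \cite{KN}.
\end{proof}

\begin{lem}\label{lem:tails}
For small $\mu$ the bore of Lemma~\ref{lem:exist} satisfies
\[
\psi_x(x,z\eta)=A(x)\big(V(h,zh)+O(\mu)\big)
\]
uniformly for $x\in\R$ and $0\le z\le 1$, with $A>0$. For each of its limiting streams the second eigenvalue of \eqref{eq:SL} is positive.
\end{lem}
\begin{proof}
Let $X_1=16\log(1/\mu)$. For $|X|\le X_1$ the formula follows from \eqref{eq:inner}, with $A=\mu p$. The two ends are alike, so consider $X>0$. Let $\hat U$ be the limiting stream and $d$ its depth. Let $\nu_j$ and $\hat e_j$ be the eigenvalues and normalized eigenfunctions of \eqref{eq:SL} for $\hat U$, $\hat\gamma$, $g_\mu$. By Lemma~\ref{lem:disp}, $\nu_1<0<\nu_3$ are bounded away from zero, $\nu_2=O(\mu^2)$, and $\hat e_2=e_2(d,\cdot)+O(\mu^2)$. On the strip $0<y<d$ put
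\[
\varphi(x,y)=\psi(x,y\eta/d)-\hat U(y)-\frac yd(\eta-d)\hat U'(y).
\]
This function is $O(e^{-\beta X})$. It solves the problem linearized around $\hat U$ up to quadratic errors, and these are $O(e^{-3X/2})$ in the local H\"older norms, since $2\beta>3/2$. Hence $a_j=\ip\varphi{\hat e_j}$ satisfies $a_j''-\nu_ja_j=O(e^{-3X/2})$.

For $j=1$ no non-zero homogeneous solution decays, and integration from $+\infty$ gives $a_1=O(\mu^{-1}e^{-3X/2})$. For $j=2$ write $\nu_2=\mu^2\lambda^2$, with $\lambda\ge0$ or $\lambda$ imaginary. If $\lambda^2\le(4/3)^2$, integration from $+\infty$ gives $a_2=C_0e^{-\lambda X}+O(\mu^{-2}e^{-3X/2})$. Here $C_0=O(\mu^{-2})$, and $C_0=0$ unless $\lambda>0$. If $\lambda^2>(4/3)^2$, the maximum principle gives $a_2=O(\mu^{-2}e^{-5X/4})$.

The part of $\varphi$ orthogonal to $\hat e_1$ and $\hat e_2$ solves a coercive problem. Cutting it off in $0<X<1/2$ and arguing as for $B_3$, with the weight $e^{5X/4}$, we find that it is $O(\mu^{-1/2}e^{-5X/4})$ locally in $L^2$. Now $C_0e^{-\lambda X}\hat e_2$ solves the linearized problem exactly, and $\varphi_x=\psi_x+O(e^{-3X/2})$. The Schauder estimates therefore give, for $X\ge1$,
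\begin{equation}\label{eq:outer}
\psi_x(x,z\eta)=C_1e^{-\lambda X}\hat e_2(zd)+O(\mu^{-2}e^{-5X/4}),
\end{equation}
where we may take $C_1=0$ unless $0<\lambda<5/4$.

At $X=X_1$ the error in \eqref{eq:outer} is $O(\mu^2p)$. Comparison with \eqref{eq:inner} at $z=1$ shows that $C_1e^{-\lambda X_1}$ is positive and comparable to $\mu p$. Thus $0<\lambda<5/4$, and $\nu_2>0$. For $X\ge X_1$ the error in \eqref{eq:outer} decays faster than $C_1e^{-\lambda X}$, so their quotient remains $O(\mu)$. Since $h=d+O(\mu^{16})$ there, the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:family} it is enough to treat a given conjugate family. Take the bore of Lemma~\ref{lem:exist}. It is $C^2$-close to $U$, so $\psi_{yy}>0$, and $\psi_y$ is negative on the bed and positive on the surface, with uniform bounds. Hence $\psi_y$ has one zero on each vertical line, at distance $O(\mu^2)$ from $y_c(h)$. By Lemmas~\ref{lem:disp} and \ref{lem:tails} we have $\psi_x>0$ at this zero, and $\psi_x<0$ on the surface. Therefore $\nabla\psi\ne0$, and $\eta'=-\psi_x/\psi_y>0$.

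To restore the value of gravity, let $b=(g/g_\mu)^{1/2}=1+O(\mu^{30})$. Then $b\psi$ solves \eqref{eq:problem} in the same domain, with the vorticity function $b\hat\gamma(\cdot/b)$ and the constants $bm$, $b^2Q_\mu$ and $g$.
\end{proof}

\subsection{The case of an undular surface}

\begin{thm}\label{thm:undular}
Let $g>0$ and $0<d_-<d_+<2d_-$. There are smooth solutions of \eqref{eq:problem}, with admissible vorticity functions, which tend to a stream of depth $d_-$ as $x\to-\infty$ and to a periodic wave with non-constant surface as $x\to+\infty$. That surface can be taken arbitrarily close to $y=d_+$.
\end{thm}
\begin{proof}
Fix a conjugate family and a small $\mu$. Near the range of $U^\mu_+$ we have $\hat\gamma=\gamma_\mu$, so by Lemma~\ref{lem:tails} this stream has eigenvalues $\nu_1<0<\nu_2$. Keep $\gamma_\mu$, $m$, $Q_\mu$ and $g_\mu$ fixed. As in \cite{KK}, we look for even periodic solutions near $U_+^\mu$, with the wave number $\xi$ as parameter. The linearized problem is self-adjoint and Fredholm of index zero, with eigenvalues $\nu_j+l^2\xi^2$, $l=0,1,\dots$. At $\xi=\sqrt{-\nu_1}$ exactly one of them vanishes, and it has a non-zero derivative in $\xi$. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}, which gives a curve of periodic solutions through the stream. Their surfaces are not flat, since $\hat e_1(d_+)\ne0$.

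In the variables $(x,z)$, let $Z_\varepsilon$ be the difference between such a solution and the stream, with $C^{2,1/2}$-norm $\varepsilon$. Let $\chi_+(X)$ be smooth, $0$ for $X\le0$ and $1$ for $X\ge1$, and put $\F_\varepsilon(Z)=\F(Z+\chi_+Z_\varepsilon)$, with $\F$ given by the same expressions as before. For large $X$ the term with $q$ is absent, both the stream and the periodic wave are exact solutions, and $(\psi^\mu,h)$ differs from the stream by $O(e^{-X})$. Hence $\F_\varepsilon(0)-\F(0)=O(\varepsilon e^{-X})$ locally in the H\"older norms.

It follows that $\F_\varepsilon$ acts between the same spaces as $\F$, and that $\F_\varepsilon\to\F$ in $C^1$ near the origin as $\varepsilon\to0$. The contraction in the proof of Lemma~\ref{lem:exist} thus persists for small $\varepsilon$. Relabelling and rescaling as before, we obtain the solution.
\end{proof}

\subsection{The case of nearly constant vorticity}
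Fix a stream $U_0$ of constant vorticity $\omega<0$ and depth $d$ which has a critical layer. These are the currents on which the cat's-eyes of \cite{EV} appear. Call a bore \emph{$(\alpha,\varepsilon)$-close} to $U_0$ if $\|\gamma-\omega\|_{C^\alpha(\R)}<\varepsilon$, and if $\eta-d$ and $\psi(x,z\eta)-U_0(zd)$ have $C^1$-norms less than $\varepsilon$.

\begin{thm}\label{thm:threshold}
If $0<\alpha<1/2$, there are monotone bores $(\alpha,\varepsilon)$-close to $U_0$ for every $\varepsilon>0$. If $1/2<\alpha<1$ and $\varepsilon$ is small, no bore is $(\alpha,\varepsilon)$-close to $U_0$.
\end{thm}
\begin{proof}
Let $E_*>E_0$ be the energy of $U_0$. For constant vorticity $\sigma=1/|\omega|$, and \eqref{eq:D} becomes
\[
D_0(E)=\big(\sqrt{2E}+\sqrt{2(E-\omega m)}\big)/|\omega|,\qquad D_0'>0 .
\]

Suppose that $\alpha<1/2$. Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and for small $a>0$ put
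\[
\delta(E)=\chi\Big(\frac{E-E_*}a\Big)\Big(d-\frac{E-E_*}g-D_0(E)\Big).
\]
Then $\delta'$ is bounded uniformly in $a$, and is supported in an interval of length $4a$. By \eqref{eq:abel}, $\A^{-1}\delta$ is $O(\sqrt a)$ and has a bounded $C^{1/2}$-seminorm. It therefore tends to zero in $C^\alpha$. Let $\sigma=1/|\omega|+\A^{-1}\delta$, with the last term multiplied by a fixed cut-off which is $1$ for $w\le E_*+1$ and $0$ for large $w$. The corresponding $\gamma$ is admissible and tends to $\omega$ in $C^\alpha$ as $a\to0$.

Since $\sigma$ is unchanged for $w\le E_0$, so is $W(m)$, and $D=D_0+\delta$ near $E_*$. We have obtained a conjugate family with $Q=2(E_*+gd)$ and $d_\pm=d\pm a/g$. Its streams tend to $U_0$ in $C^1$, because their initial data and second derivatives converge. Choose first $a$ and then $\mu$ small, and apply Theorem~\ref{thm:main}.

Suppose that $\alpha>1/2$, and that a bore is $(\alpha,\varepsilon)$-close to $U_0$. Then $\gamma<0$, and $\sigma-1/|\omega|$ is $O(\varepsilon)$ in $C^\alpha$. Both limiting streams have a critical layer and an energy near $E_*$. The identity
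\[
\frac d{dE}\int_{w_0}^E\frac{\sigma(w)\,dw}{\sqrt{E-w}}=\frac{\sigma(E)}{\sqrt{E-w_0}}+\frac12\int_{w_0}^E\frac{\sigma(E)-\sigma(w)}{(E-w)^{3/2}}\,dw
\]
shows that $D'=D_0'+O(\varepsilon)>0$ near $E_*$. Then \eqref{eq:bern} has at most one solution there, and the two depths coincide. This is a contradiction.
\end{proof}

\section{The particle paths}\label{sec:paths}
In the moving frame the particles follow the Hamiltonian vector field $(\psi_y,-\psi_x)$, so their paths are the level curves of $\psi$. The phase portrait of a bore is like that of \cite{EV}, except that only half of one cat's-eye remains and this half is infinitely long.

\begin{thm}\label{thm:paths}
For the bores of Theorem~\ref{thm:main} the critical layer $\{u=c\}$ is a smooth graph $y=y_*(x)$. In the moving frame the fluid consists of three regions:
\begin{itemize}
\item[i)] a lower layer, in which the particles pass from the deep end to the shallow end;
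\item[ii)] a middle region, in which they come from the shallow end above the critical layer, cross it once, and return to the shallow end below it;
\item[iii)] an upper layer, in which they pass from the shallow end to the deep end.
\end{itemize}
In particular no streamline is closed.
\end{thm}
\begin{proof}
The first statement follows from $\psi_{yy}>0$ and the signs of $\psi_y$ on the bed and the surface. We saw in the proof of Theorem~\ref{thm:main} that $\psi_x>0$ on the critical layer. Hence the least value $\psi(x,y_*(x))$ of $\psi$ on a vertical line increases strictly, between limits $s_-<s_+$.

A level set $\{\psi=l\}$ with $l\ge s_+$ does not meet the critical layer. It consists of at most two graphs over the whole line, with $u<c$ below the layer and $u>c$ above it. For $s_-<l<s_+$ the level set meets the critical layer at one point, and consists of two graphs over the half-line to the left of that point. At that point $v=-\psi_x<0$. There are no stagnation points, so each particle traverses its whole streamline.
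\end{proof}

The returning particles can support only a limited difference in level.

\begin{thm}\label{thm:three}
Consider any bore with $\gamma<0$ whose limiting streams both have a critical layer. Then $d_+<3d_-$.
\end{thm}
\begin{proof}
By the horizontal momentum equation and the boundary conditions, the flow force $\int_0^\eta(P-P_0+\psi_y^2)\,dy$ is independent of $x$. For a stream it equals $gd^2/2+\int_0^dU'^2\,dy$.

Let $u_-=|U_-'|$ be the speed in the shallow stream. By \eqref{eq:bern} the two energies differ by $g(d_+-d_-)$. At the same value of $\psi$, and on the same side of the critical layer, the speed $u_+$ in the deep stream is thus given by $u_+^2=u_-^2-2g(d_+-d_-)$. Where the right-hand side is negative that value of $\psi$ is not attained, and we put $u_+=0$. Since $U'^2\,dy=|U'|\,|d\psi|$, equality of the flow forces reads
\[
\frac g2(d_+^2-d_-^2)=\int_0^{d_-}u_-(u_--u_+)\,dy\le\int_0^{d_-}(u_-^2-u_+^2)\,dy<2g(d_+-d_-)\,d_- .
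\]
The last inequality is strict because $u_-$ vanishes at the critical layer. Hence $d_++d_-<4d_-$.
\end{proof}

\section{Summary and discussion}\label{sec:summary}
We have shown that a single layer of homogeneous ideal fluid carries steady bores, both monotone and undular, without dissipation or external forcing. They need not be small: the depth may increase by any factor less than two. This does not conflict with the non-existence theorems. In a unidirectional flow the two ends have the same streamlines, whereas here the shallow end has an additional band of them, which turns at the critical layer.

The vorticity function is constructed together with the bore, and it cannot be prescribed freely. Theorem~\ref{thm:threshold} makes this precise near a linear current, except for the borderline exponent $\alpha=1/2$. The construction is robust in another sense, since it applies to every conjugate family.

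Three questions are left open. We do not know which ratios between $2$ and $3$ occur for flows with one critical layer. Our bores have a critical layer at both ends, and we do not know whether a bore can advance into a unidirectional stream. Finally, we have not studied stability, which would be the first step in relating these solutions to the bores observed in rivers.

\end{document}
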